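\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,linkcolor={blue},citecolor={red}]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\div{\hbox{\rm div}\,}
\def\R{{\mathbb R}}
\def\we{{\mathbf w}}
\def\n{{\mathbf n}}
\def\e{{\varepsilon}}
\def\E{{\mathcal E}}
\def\K{{\mathcal K}}
\def\Lc{{\mathcal L}}

\begin{document}

\title{On the decay of the vorticity of arbitrary $D$-solutions\\ to the plane steady Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1978 Gilbarg and Weinberger proved that the vorticity of a bounded steady Navier--Stokes flow with finite Dirichlet integral in a plane exterior domain is $o(r^{-3/4})$. We show that it is always $o(r^{-4/5})$. No smallness or symmetry is assumed, and the flux and the velocity at infinity are arbitrary. The result follows from a scale-invariant interior estimate of the vorticity by the Dirichlet integral and by the flux of the gradient of the Bernoulli pressure through its level lines. The exponent $4/5$ in this estimate is optimal: we construct flows in an exterior domain cut along a ray whose vorticity decays no faster than $r^{-4/5-\e}$.
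\end{abstract}

\section{Introduction and main results}

This paper deals with the behavior at infinity of solutions to the steady Navier--Stokes system
\begin{equation}\tag{NS}\label{NS}
\left\{
\begin{aligned}
&-\Delta\we+(\we\cdot\nabla)\we+\nabla p=\mathbf 0\ \ \mathrm{in}\ \Omega,\\
&\nabla\cdot\we=0\ \ \mathrm{in}\ \Omega,
\end{aligned}
\right.
\end{equation}
where $\Omega\subset\R^2$ is a domain. As usual, $\we$ is called a $D$-solution if
$$\int_\Omega|\nabla\we|^2<+\infty.$$
Every $D$-solution is smooth in $\Omega$. We write $z=(x,y)$, $r=|z|$, and denote by $B_r$, $S_r$ the disk and the circle of radius $r$ about the origin. The mean value of $\we$ over $S_r$ is $\bar\we(r)$. The vorticity and the Bernoulli pressure are
$$\omega=\partial_yw_1-\partial_xw_2,\qquad \Phi=p+\tfrac12|\we|^2 .$$

The interest in this class comes from the problem of flow around an obstacle, in which $\Omega$ is an exterior domain and \eqref{NS} is supplemented by
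\begin{equation}\tag{OBS}\label{OBS}
\we|_{\partial\Omega}=\mathbf 0,\qquad \we(z)\to\lambda\mathbf e_1\ \ \text{as }|z|\to\infty .
\end{equation}
For every $\lambda$, the method of J.~Leray \cite{L33} produces a $D$-solution vanishing on $\partial\Omega$. By a theorem of M.~Korobkov, K.~Pileckas and R.~Russo \cite{KPR19,KPR20}, every $D$-solution in an exterior domain tends uniformly to some vector $\we_0$. For the Leray solution, the equality $\we_0=\lambda\mathbf e_1$ has been proved for small $\lambda$ \cite{KR22} and under an energy restriction \cite{Z26}. In general it is not even known whether $\we_0\ne\mathbf 0$.

If $\we_0\neq\mathbf0$, the far field is well understood: it is an Oseen wake, see \cite{Sa99} and \cite[Chapter~XII]{G11}. The difficult case is $\we_0=\mathbf0$, which includes the Liouville conjecture of C.J.~Amick \cite{A88} for \eqref{OBS} with $\lambda=0$. Here the velocity has no universal algebraic rate of decay, as one sees from Hamel's $D$-solutions $\we=-(1+\alpha)r^{-1}\mathbf e_r+r^{-\alpha}\mathbf e_\theta$, $\alpha>0$. But D.~Gilbarg and H.F.~Weinberger found that its derivatives do have one.

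\begin{theorem}[\cite{GW78}]\label{thGW}
Let $\we$ be a bounded $D$-solution to \eqref{NS} in an exterior domain. Then
\begin{equation}\label{GW}
\omega=o(r^{-3/4}),\qquad \nabla\we=o(r^{-3/4}\ln r)\qquad\text{as }r\to\infty .
\end{equation}
\end{theorem}

The boundedness is now known to be automatic \cite{KPR20}. The argument of \cite{GW78} has been carried over to solutions with $\nabla\we\in L^q$ \cite{KTW} and to the half-plane with slip conditions \cite{WW}, and its local form is used in \cite{Z26}. As far as we know, the exponent $3/4$ itself has not been improved. Our main result is the following.

\begin{theorem}[{\bf decay of the vorticity}]\label{thmain}
Let $\we$ be a $D$-solution to \eqref{NS} in an exterior domain. Then there is a constant $C$, depending on the solution, such that for all large $r$
\begin{equation}\label{main1}
\max_{S_r}|\omega|\le \frac{C}{r^{4/5}}\biggl(\int_{r/2<|z|<2r}|\nabla\we|^2\biggr)^{2/5}.
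\end{equation}
In particular,
\begin{equation}\label{main2}
\omega=o(r^{-4/5})\quad\text{as }r\to\infty,\qquad\text{and}\qquad \int^\infty\max_{S_r}|\omega|^{5/2}\;r\,dr<\infty .
\end{equation}
\end{theorem}

\begin{corollary}\label{corgrad}
Under the assumptions of Theorem~\ref{thmain},
$$|\nabla\we|+|\nabla p|=o(r^{-4/5}\ln r)\qquad\text{as }r\to\infty .$$
\end{corollary}

Nothing is assumed here about the boundary data, the flux or the limit $\we_0$. Thus the results apply, for instance, to all Leray solutions of \eqref{OBS} at all Reynolds numbers.

Theorem~\ref{thmain} is deduced from a local inequality. Its model is the recent basic velocity estimate of M.~Korobkov and X.~Ren.

\begin{theorem}[\cite{KR24}]\label{thKR}
Let $\we$ be a $D$-solution to \eqref{NS} in $B_R$. Then
$$\sup_{B_{R/2}}|\we-\bar\we(R)|\le C\biggl(\int_{B_R}|\nabla\we|^2\biggr)^{1/2}$$
with a universal constant $C$.
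\end{theorem}

To state the counterpart for the vorticity we need one more quantity. For an open set $G$ put
\begin{equation}\label{defE}
\E(G)=\sup_{J}\ \frac1{|J|}\int_{\{z\in G:\,\Phi(z)\in J\}}|\nabla\Phi|^2,
\end{equation}
where $J$ runs over all bounded open intervals of $\R$. By the coarea formula, $\E(G)$ is the essential supremum in $t$ of the flux of $\nabla\Phi$ through the level line $G\cap\{\Phi=t\}$. We call it the {\it Bernoulli flux}. It scales in the same way as the Dirichlet integral, and it is finite near infinity for every exterior $D$-solution (Lemma~\ref{lemE}).

\begin{theorem}[{\bf the basic vorticity estimate}]\label{thloc}
Let $\we$ be a $D$-solution to \eqref{NS} in $B_R$, and let $D=\int_{B_R}|\nabla\we|^2$. Then
\begin{equation}\label{loc}
|\omega(0)|\le C_*\biggl(\frac{D^{2/5}\bigl(D+\E(B_R)\bigr)^{1/5}}{R^{4/5}}+\frac{D^{1/2}}{R}\bigl(1+R|\bar\we(R)|\bigr)^{1/6}\biggr)
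\end{equation}
with a universal constant $C_*$.
\end{theorem}

For bounded velocities the second term is $O(R^{-5/6})$, so the first term is the principal one.

\subsection{Sharpness of the exponent}

Consider an exterior domain cut along a ray,
$$\Omega_*=\{z:\ |z|>R_0,\ |\arg z|<\pi\}.$$
If $\we$ is a bounded $D$-solution in $\Omega_*$ with $\E(\Omega_*)<\infty$, then Theorem~\ref{thloc} gives $\omega=o(r^{-4/5})$ in every sector $|\arg z|\le\theta_0<\pi$. This exponent is the best possible.

\begin{theorem}\label{thsharp}
For every $\e>0$ there exist $R_0>0$, $c>0$ and a $D$-solution $\we$ to \eqref{NS} in $\Omega_*$ such that $\E(\Omega_*)<\infty$, the field $\we$ is bounded and tends uniformly to zero at infinity, and
$$\omega(z)\ge c\,|z|^{-4/5-\e}$$
along a curve on which $|z|\to\infty$ and $\arg z\to0$.
\end{theorem}

So any improvement of the exponent in Theorem~\ref{thmain} would have to use that the flow closes up around the origin, beyond the mere finiteness of $\E$. We do not know whether $4/5$ is optimal in an uncut exterior domain. We also stress that the present results settle neither the solvability of \eqref{OBS} for large $\lambda$ nor Amick's conjecture.

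\medskip

Here is the heuristic reason for the number $4/5$. A wake in a stream of speed $U$ has width $\sqrt{r/U}$ at distance $r$. For $U\lesssim1$ the finiteness of $\int\omega^2$ then gives \eqref{GW}, and the worst case is a fast stream. However, the Bernoulli flux of such a wake is about $|\omega|Ur$. If this flux is bounded, strong vorticity can only be carried by a slow stream, in which the wake is wide. The two restrictions meet at $U\sim r^{-1/5}$, $\omega\sim r^{-4/5}$.

A general solution need not look like a wake, and its streamlines may be arbitrarily complicated. The key step of the proof, inequality \eqref{cut} below, makes no assumption on them. It uses the fact that the components of a set $\{\omega>t\}$ are simply connected, and it bounds the amount of fluid passing through a cross-cut of such a component. For this we localize the enstrophy balance on the upstream side of the cut by a function of $\Phi$. The use of the level lines of $\omega$ and $\Phi$ goes back to \cite{A88}, and the flux of $\nabla\Phi$ through level lines plays a central role in \cite{KPR15}. The last step is a differential inequality of Carleman type. The example of Theorem~\ref{thsharp} is a weak wake in a slowly decelerating potential stream. We construct it in the potential coordinates of that stream, a classical device of Boussinesq.

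Section~\ref{secprel} contains the auxiliary facts, and Section~\ref{secproofs} the proofs.

\section{Preliminaries}\label{secprel}

\subsection{The vorticity and the Bernoulli pressure}

Integrals without an indicated measure are taken with respect to area, and $ds$ is arc length. We put $(a,b)^\bot=(-b,a)$ and $\nabla^\bot=(-\partial_y,\partial_x)$. Locally $\we^\bot=\nabla\psi$, where $\psi$ is the stream function, and $\Delta\psi=\omega$. The momentum equation can be written as
\begin{equation}\label{gradPhi}
\nabla\Phi=\omega\,\we^\bot-\nabla^\bot\omega .
\end{equation}
Hence $\we\cdot\nabla\Phi=\we^\bot\cdot\nabla\omega$, and taking the curl and the divergence of \eqref{gradPhi} we get
\begin{equation}\label{eqs}
\Delta\omega=\we\cdot\nabla\omega,\qquad \Delta\Phi=\we\cdot\nabla\Phi+\omega^2 .
\end{equation}
In particular, $\omega$ satisfies the maximum and the minimum principle. Multiplying \eqref{gradPhi} by $\nabla\omega$ gives $\omega\,\we\cdot\nabla\Phi=\nabla\Phi\cdot\nabla\omega$. Thus
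\begin{equation}\label{elim}
|\omega|\,|\we|\le|\nabla\Phi|+|\nabla\omega|,\qquad |\omega|\,|\we\cdot\nabla\Phi|\le|\nabla\Phi|\,|\nabla\omega| .
\end{equation}
These inequalities allow us to eliminate the velocity wherever the vorticity is large.

Testing \eqref{eqs}$_1$ with $\varphi^2\omega$, where $\varphi$ is a cut-off function, one obtains the following standard fact.

\begin{lemma}\label{lemCac}
If $\we$ solves \eqref{NS} in $B_1$ and $|\we|\le U$, then
$$\int_{B_{1/2}}|\nabla\omega|^2\le C(1+U)\int_{B_1}|\nabla\we|^2$$
with a universal constant $C$.
\end{lemma}

We also need the known convergence results.

\begin{theorem}[\cite{GW78,KPR19,KPR20}]\label{thconv}
If $\we$ is a $D$-solution to \eqref{NS} in an exterior domain, then $p$ and $\we$, and hence $\Phi$, converge uniformly to finite limits as $|z|\to\infty$.
\end{theorem}

\subsection{The Bernoulli flux}

\begin{lemma}\label{lemE}
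Let $G$ be an unbounded domain with piecewise smooth boundary. Let $\we$ be a solution to \eqref{NS} in $G$, smooth up to the boundary, such that $\Phi(z)\to0$ as $|z|\to\infty$. Then
$$\E(G)\le\int_G\omega^2+\int_{\partial G}\bigl(|\nabla\Phi|+|\Phi|\,|\we|\bigr)\,ds .$$
For $G=\Omega_*$ both sides of the cut are included in $\partial G$.
\end{lemma}

\begin{proof}
First let $0\notin\bar J$. Put $g(t)=\int_0^t\mathbf 1_J$ and $g_1(t)=\int_0^tg$. These functions vanish near $t=0$, and $|g|\le|J|$, $|g_1(t)|\le|J|\,|t|$. By \eqref{eqs}$_2$,
$$\div\bigl(g(\Phi)\nabla\Phi-g_1(\Phi)\we\bigr)=\mathbf 1_J(\Phi)|\nabla\Phi|^2+g(\Phi)\,\omega^2\qquad\text{a.e.}$$
The field on the left is Lipschitz and has bounded support. Integration over $G$ gives the required bound for the quotient in \eqref{defE}. A general interval is split at $0$, and one uses monotone convergence and the fact that $\nabla\Phi=0$ a.e.\ on $\{\Phi=0\}$.
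\end{proof}

\subsection{Two wake profiles}\label{secprof}

This subsection is needed only for Theorem~\ref{thsharp}. The Oseen profile $se^{-s^2/4}$ solves $h''+\frac s2h'+h=0$. We approximate it from above and from below. Let $\sigma\in(0,1)$ and let $n\ge2+8/\sigma$ be an integer. For $s\ge0$ put
$$\tau=\frac{s^2}{4n},\quad q_\pm=1\pm\tau,\quad h_+=s\,q_+^{-n},\quad h_-=s\max\{q_-,0\}^{n},\quad \beta_\pm=1\mp\sigma .$$
Then $h_\pm\in C^2$ and $0\le h_-\le h_+$. Put $\tilde h_\pm=h_\pm(1+q_\pm^{-2})$, with $\tilde h_-=0$ where $q_-\le0$.

\begin{lemma}\label{lemprof}
For $s\ge0$ we have
\begin{equation}\label{prof1}
\mp\Bigl(h_\pm''+\frac s2h_\pm'+\beta_\pm h_\pm\Bigr)\ge\frac\sigma4\,\tilde h_\pm,\qquad
h_\pm+s|h_\pm'|+(1+s^2)|h_\pm''|\le C_n\tilde h_\pm .
\end{equation}
Moreover, there is $S\ge2\sqrt n$ such that
\begin{equation}\label{prof2}
\frac s2h_+'+\beta_+h_+\le-h_+,\qquad h_+''\le\frac1{38}h_+\qquad\text{for }s\ge S .
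\end{equation}
\end{lemma}

\begin{proof}
Where $h_\pm>0$, differentiation gives
$$\frac{sh_\pm'}{h_\pm}=1-\frac{s^2}{2q_\pm},\qquad \frac{h_\pm''}{h_\pm}=-\frac3{2q_\pm}+\Bigl(1\pm\frac1n\Bigr)\frac{s^2}{4q_\pm^2}.$$
This implies \eqref{prof1}$_2$. It also implies \eqref{prof2}, because $sh_+'/h_+\to1-2n$ and $h_+''/h_+\to0$ as $s\to\infty$. Further,
$$\mp\Bigl(h_\pm''+\frac s2h_\pm'+\beta_\pm h_\pm\Bigr)-\frac\sigma4\tilde h_\pm
=\frac{h_\pm}{q_\pm^2}\Bigl[\frac{3\sigma}4q_\pm^2-\frac\sigma4+\Bigl(n\mp\frac32\Bigr)\tau^2-\frac52\tau\Bigr].$$
Since $q_\pm^2\ge1-2\tau$, the bracket is at least $\frac\sigma2-4\tau+\frac8\sigma\tau^2\ge0$.
\end{proof}

\section{Proofs}\label{secproofs}

In the proof of Theorem~\ref{thloc} the letters $C$, $c$ stand for positive universal constants. In the other proofs they may depend on the solution or on the fixed parameters.

\medskip
\noindent{\bf\large Proof of Theorem~\ref{thloc}.} The proof consists of four steps.

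\medskip
{\sc Step 1. Reductions.} Let $\we$ be a solution in a neighborhood of $\bar B_R$, and let $D$, $E$, $U$ be positive numbers with
\begin{equation}\label{DEU}
\int_{B_R}|\nabla\we|^2\le D\le E,\qquad \E(B_R)\le E,\qquad \sup_{B_R}|\we|\le U .
\end{equation}
We shall prove that
\begin{equation}\label{goal}
R\,|\omega(0)|\le C\Bigl(D^{2/5}E^{1/5}R^{1/5}+D^{1/2}(1+UR)^{1/6}\Bigr).
\end{equation}
This implies \eqref{loc}. Indeed, apply \eqref{goal} in $B_{R/2}$ with $E=D+\E(B_R)$ and with $U=|\bar\we(R)|+C\sqrt D$, which is allowed by Theorem~\ref{thKR}. The extra term is absorbed because $(R\sqrt D)^{1/6}\le1+(R\sqrt D)^{1/5}$.

Let $z_0$ be a maximum point of $(R-|z|)|\omega(z)|$ in $\bar B_R$. We may assume that the maximum is positive. Put $m=|\omega(z_0)|$ and $\rho=\frac12(R-|z_0|)$. Then $R|\omega(0)|\le2\rho m$, and $|\omega|\le2m$ in the disk of radius $\rho$ about $z_0$. The right-hand side of \eqref{goal} increases with $R$, so it suffices to prove \eqref{goal} for this smaller disk.

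The scaling $\we\mapsto\rho\,\we(z_0+\rho\,\cdot)$ multiplies $\omega$, $D$, $E$ by $\rho^2$ and $U$ by $\rho$, and it preserves \eqref{goal}. A reflection of the plane changes the sign of $\omega$. So from now on we assume \eqref{DEU} and
\begin{equation}\label{norm}
R=1,\qquad \omega(0)=m>0,\qquad |\omega|\le2m\ \text{ in }B_1 .
\end{equation}
Put
$$\delta=\frac D{m^2},\qquad A_1=\frac{\delta^2E}m=\frac{D^2E}{m^5},\qquad A_2=\delta^3(1+U)=\frac{D^3(1+U)}{m^6}.$$
In this notation \eqref{goal} is equivalent to
\begin{equation}\label{goal2}
\max\{A_1,A_2\}\ge c .
\end{equation}
Since $A_2\ge\delta^3$, we may assume that $\delta\le\delta_0$, where $\delta_0<1$ is a small universal constant. Finally, put
$$V=\{z\in B_1:\ \omega(z)>m/4\}.$$
As $\omega^2\le2|\nabla\we|^2$, the area of $V$ is at most $32\delta$.

\medskip
{\sc Step 2. The flux through a cross-cut.} Denote by $w_r$ the radial component of $\we$. Let $r\le\frac12$, and let $I$ be a component of $V\cap S_r$ which is an arc with two distinct endpoints. Suppose that $w_r$ has no zeros on $I$. Let $I'\subset I$ be a subarc on which $\omega\ge m/2$, and put
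$$\Lambda=\int_{I'}|w_r|\,ds,\qquad \ell=\frac1m\int_I|\nabla\omega|\,ds .$$
We claim that
\begin{equation}\label{cut}
\Lambda\le C\biggl(\ell+\delta+\sqrt{\frac Em}+\frac{\delta E}m\biggr).
\end{equation}
Note that $U$ does not enter this inequality.

We may assume that $\Lambda>\ell$. By \eqref{gradPhi}, the derivative of $\Phi$ along $S_r$ is bounded by $2m|w_r|+|\nabla\omega|$. Hence $\Phi(I')$ is an interval of length at most
$$L:=3m\Lambda .$$
Take a smooth function $\chi:\R\to[0,1]$ which equals $1$ on $\Phi(I')$, is supported in an open interval $J$ of length $3L$, and satisfies $|\chi'|\le C/L$. Take also $\varphi\in C_0^\infty(B_1)$ with $0\le\varphi\le1$, $|\nabla\varphi|\le C$ and $\varphi=1$ on $\bar B_{1/2}$. Put
$$\vartheta=\varphi\,\chi(\Phi),\qquad W=V\cap\{\Phi\in J\}.$$
Then $\vartheta=1$ on $I'$. By the definition of the Bernoulli flux and the bound on the area of $V$,
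\begin{equation}\label{band}
\int_W|\nabla\Phi|^2\le3EL,\qquad \int_W|\nabla\Phi|\le C\sqrt{\delta EL}.
\end{equation}

By the minimum principle, the interior of any Jordan curve lying in $V$ is contained in $V$. Therefore the component $V_0$ of $V$ containing $I$ is simply connected. The arc $I$ is a cross-cut of $V_0$, so $V_0\setminus I$ has exactly two components, one adjacent to each side of $I$. Let $V^-$ be the upstream component, that is, the one whose outward normal $\n$ on $I$ satisfies $\we\cdot\n=|w_r|$.

Put $v=(\omega-m/4)_+$. By \eqref{eqs}$_1$,
$$\div\bigl(v^2\we-\nabla(v^2)\bigr)=-2|\nabla v|^2\qquad\text{a.e.}$$
We multiply this by $\vartheta^2$ and integrate over $V^-$:
\begin{equation}\label{balance}
\int_I\vartheta^2v^2|w_r|\,ds+2\int_{V^-}\vartheta^2|\nabla v|^2
=\int_I\vartheta^2\partial_{\n}(v^2)\,ds+\int_{V^-}\bigl(v^2\we-2v\nabla v\bigr)\cdot\nabla(\vartheta^2).
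\end{equation}
No regularity of $\partial V_0$ is needed for this. One first replaces $m/4$ in the definition of $v$ by a slightly larger number, so that $\vartheta v|_{V_0}$ has compact support in $V_0$, and then passes to the limit.

The first integral on the left of \eqref{balance} is at least $m^2\Lambda/16$, and the first integral on the right is at most $4m^2\ell$. The last integrand vanishes outside $W$. On $W$ we have $0<v<\omega\le2m$ and $\nabla v=\nabla\omega$. Hence, using \eqref{elim} in the second line,
\begin{align*}
|v\nabla v\cdot\nabla(\vartheta^2)|&\le Cm\,\vartheta|\nabla v|\Bigl(1+\frac{|\nabla\Phi|}L\Bigr),\\
|v^2\we\cdot\nabla(\vartheta^2)|&\le Cm\,\vartheta\,\omega\Bigl(|\we|+\frac{|\we\cdot\nabla\Phi|}L\Bigr)
\le Cm|\nabla\Phi|+Cm\,\vartheta|\nabla v|\Bigl(1+\frac{|\nabla\Phi|}L\Bigr).
\end{align*}
By Young's inequality and \eqref{band}, the last integral in \eqref{balance} does not exceed
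$$\int_{V^-}\vartheta^2|\nabla v|^2+Cm^2\Bigl(\delta+\frac EL\Bigr)+Cm\sqrt{\delta EL}.$$
We absorb the first term, divide by $m^2$ and recall that $L=3m\Lambda$. This gives
$$\Lambda\le C\biggl(\ell+\delta+\frac E{m\Lambda}+\sqrt{\frac{\delta E\Lambda}m}\biggr).$$
One of the four terms in the brackets is at least $\Lambda/(4C)$, and in each case \eqref{cut} follows.

\medskip
{\sc Step 3. Good circles.} Call a radius $r\in(\frac18,\frac12)$ {\it good} if
\begin{equation}\label{good}
\int_{S_r}|\nabla\we|^2\,ds\le C_0D,\qquad \int_{S_r}|\nabla\omega|^2\,ds\le C_0(1+U)D .
\end{equation}
By Lemma~\ref{lemCac} we can fix a universal $C_0$ so that the other radii form a set of measure at most $\frac1{16}$. For a good $r$,
\begin{equation}\label{len}
\mathrm{length}\,(V\cap S_r)\le C\delta .
\end{equation}
If $\delta_0$ is small, every component of $V\cap S_r$ is therefore an arc with two distinct endpoints.

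Let $r$ be good, let $I'$ be a component of $S_r\cap\{\omega>m/2\}$, and let $I$ be the component of $V\cap S_r$ containing it. If $w_r$ has no zeros on $I$, then \eqref{cut} applies, and by \eqref{good}, \eqref{len} we have
$$\ell\le\frac Cm\sqrt{\delta(1+U)D}=C\delta\sqrt{1+U}.$$
If $w_r$ has a zero on $I$, then everywhere on $I$
$$|w_r|\le\int_I\Bigl(|\nabla\we|+\frac Ur\Bigr)ds\le C\bigl(\sqrt{\delta D}+\delta U\bigr)=C\delta(m+U).$$
So in both cases
\begin{equation}\label{defb}
\int_{I'}|w_r|\,ds\le Cb,\qquad b:=\sqrt{\frac Em}+\frac{\delta E}m+\delta\sqrt{1+U}+\delta^2(m+U).
\end{equation}

\medskip
{\sc Step 4. A differential inequality.} Put $u=(\omega-m/2)_+$ and $Y(r)=\int_{B_r}|\nabla u|^2$. The function $Y$ is Lipschitz and nondecreasing. By \eqref{len}, for almost every good $r$,
\begin{equation}\label{L1}
\int_{S_r}|\nabla u|\,ds\le C\sqrt{\delta\,Y'(r)} .
\end{equation}
By the maximum principle and \eqref{norm}, each circle $S_r$ contains a point where $u\ge m/2$. A good circle also contains a point where $u=0$. Thus \eqref{L1} gives $Y'(r)\ge cm^2/\delta$. Integrating over the good radii in $(\frac18,\frac14)$, we get
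\begin{equation}\label{lower}
Y(1/4)\ge\frac{c\,m^2}\delta .
\end{equation}

On the other hand, \eqref{eqs}$_1$ implies
$$Y(r)=\int_{S_r}\Bigl(u\,\partial_ru-\frac12u^2w_r\Bigr)ds .$$
Let $r$ be good. The function $u$ vanishes at the ends of each component $I'$ of $S_r\cap\{u>0\}$, so $\max_{I'}u^2\le2m\int_{I'}|\nabla u|\,ds$. We multiply this by \eqref{defb}, sum over the components and use \eqref{L1}. The result is
$$Y(r)\le Cm(1+b)\int_{S_r}|\nabla u|\,ds\le Cm(1+b)\sqrt{\delta\,Y'(r)} .$$
In other words, $(-1/Y)'\ge c\,m^{-2}(1+b)^{-2}\delta^{-1}$ at almost every good $r\in(\frac14,\frac12)$. Integration yields
\begin{equation}\label{upper}
Y(1/4)\le Cm^2(1+b)^2\delta .
\end{equation}

Comparing \eqref{lower} and \eqref{upper}, we find $\delta(1+b)\ge c$. For small $\delta_0$ this gives $\delta b\ge c$. Since $\delta^3m=\delta^2D/m\le A_1$ and $\delta\le1$, the definition of $b$ shows that
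$$c\le\delta b\le\sqrt{A_1}+2A_1+\sqrt{A_2}+A_2 .$$
This proves \eqref{goal2}, and with it Theorem~\ref{thloc}. \qed

\bigskip
\noindent{\bf\large Proof of Theorem~\ref{thmain}.} Choose $R_0\ge1$ so that the closure of $G=\{|z|>R_0\}$ lies in the flow domain. By Theorem~\ref{thconv} the velocity is bounded in $G$, and we can normalize the pressure so that $\Phi\to0$ at infinity. Then $\E(G)<\infty$ by Lemma~\ref{lemE}.

For $r>2R_0$ denote by $D_r$ the Dirichlet integral over $\{r/2<|z|<2r\}$. Theorem~\ref{thloc}, applied in the disks of radius $r/2$ with centers on $S_r$, gives
$$\max_{S_r}|\omega|\le C\bigl(D_r^{2/5}r^{-4/5}+D_r^{1/2}r^{-5/6}\bigr)\le CD_r^{2/5}r^{-4/5}.$$
This is \eqref{main1}. Both assertions of \eqref{main2} follow, because $D_r\to0$ and $\int^\infty D_r\,dr/r<\infty$. \qed

\bigskip
\noindent{\bf\large Proof of Corollary~\ref{corgrad}.} Let $r=|z|$ be large. Let $B$ be the disk of radius $r/4$ about $z$, and let $M$ be the supremum of $|\omega|$ over the concentric disk of radius $r/2$. By Theorem~\ref{thmain}, $M=o(r^{-4/5})$. Since $\we$ is bounded, the interior gradient estimate for \eqref{eqs}$_1$ in unit disks gives $|\nabla\omega|\le CM$ in $B$.

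The logarithmic potential $N=\frac1{2\pi}\ln|\cdot|*(\omega\mathbf 1_B)$ satisfies $\|\nabla^2N\|_{L^2}\le CMr$ and
$$|\nabla^2N(z)|\le CM+C\int_B\frac{|\omega(z')-\omega(z)|}{|z'-z|^2}\,dz'\le CM\ln r .$$
The field $\we^\bot-\nabla N$ is harmonic in $B$. By the mean value property, its gradient at $z$ is at most $Cr^{-1}(\|\nabla\we\|_{L^2(B)}+Mr)$. This proves the estimate for $\nabla\we$. The estimate for $\nabla p$ follows from $|\nabla p|\le|\nabla\omega|+|\we|\,|\nabla\we|$. \qed

\bigskip
\noindent{\bf\large Proof of Theorem~\ref{thsharp}.} Fix $\kappa\in(\frac25,\frac12)$ and $\sigma>0$ such that
\begin{equation}\label{param}
\kappa+2\sigma<\frac12,\qquad \frac{1+\sigma}a<\frac45+\e,\qquad\text{where }a=1+\frac\kappa2 .
\end{equation}
Put $\mu=\frac12-\kappa-\sigma\in(0,\frac1{10})$, and fix $n$ and $h_\pm$ as in subsection~\ref{secprof}.

We use the conformal coordinate $\zeta=\xi+i\eta$ defined by $z=\zeta^a/a$. Since $|dz/d\zeta|^2=|\zeta|^\kappa$, the equations for the stream function and the vorticity become
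\begin{equation}\label{sys}
\Delta\psi=|\zeta|^\kappa\omega,\qquad \Lc_\psi\omega:=\Delta\omega-\psi_\eta\omega_\xi+\psi_\xi\omega_\eta=0 .
\end{equation}
Here and in Steps 1--3 all derivatives are taken in $\zeta$. We shall perturb the solution $\psi=\eta$, $\omega=0$.

As a coordinate along the stream we use
$$X=\frac{10\xi+9|\zeta|}{19}.$$
We have $\frac1{19}\le X_\xi\le1$ and $|\nabla X|\le1$, so $(\xi,\eta)\mapsto(X,\eta)$ is a bi-Lipschitz map of the plane. On the set $\{X>0\}$,
\begin{equation}\label{propX}
|\Delta X|\le\frac1X,\qquad |X_\eta|\le\frac{|\eta|}X,\qquad 1-X_\xi\le C\frac{\eta^2}{X^2}.
\end{equation}
Let $T>1$ be a large parameter, and put
$$Q=\{X>T,\ \eta>0\},\qquad t=\eta/\sqrt X,\qquad \e_T=T^{-\mu/2}.$$
In Steps 1 and 2 the constants do not depend on $T$ or on the function $f$ introduced below.

\medskip
{\sc Step 1. The stream function.} Let $\K$ be the set of all continuous functions $f$ on $\bar Q$ such that
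$$0\le f\le2\cdot4^n\,X^{-1+\sigma}h_+(t).$$
It is a closed convex subset of the Banach space $C_0(\bar Q)$ of continuous functions tending to zero at infinity. For $f\in\K$ put $F=|\zeta|^\kappa f$. Since $|\zeta|\le CX(1+t)$ in $Q$, we have
\begin{equation}\label{estF}
F\le CX^{-\frac12-\mu}\,t\,(1+t)^{-3},\qquad F+\frac F\eta\le Cg,\quad\text{where }g=X^{-\frac12-\mu}(1+t)^{-2}.
\end{equation}
Using $|\zeta-\zeta'|\ge c\,|X-X'|^{1-\mu}|\eta-\eta'|^\mu$ and integrating first in $\eta'$, we get for every $\zeta$
\begin{equation}\label{pot}
\int_Q\frac{g(\zeta')}{|\zeta-\zeta'|}\,d\xi'd\eta'\le C\int_T^\infty\frac{dX'}{(X')^{3\mu/2}\,|X-X'|^{1-\mu}}\le C\e_T .
\end{equation}
The Green function $\mathcal G=\frac1{2\pi}\ln\bigl(|\zeta-\zeta'|/|\zeta-\overline{\zeta'}|\bigr)$ of the upper half-plane satisfies
$$\frac{|\mathcal G|}\eta+|\nabla_\zeta\mathcal G|\le\frac C{|\zeta-\zeta'|},\qquad |\partial_\xi\mathcal G|\le\frac{C\eta}{\eta'\,|\zeta-\zeta'|}.$$
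Define $\psi=\eta+\int_Q\mathcal G(\cdot,\zeta')F(\zeta')\,d\xi'd\eta'$. Then $\psi\in W^{2,k}_{\rm loc}$ for all $k<\infty$, $\psi=0$ for $\eta=0$, and $\Delta\psi=F$ in $Q$. By \eqref{estF} and \eqref{pot},
\begin{equation}\label{estpsi}
|\nabla(\psi-\eta)|\le C\e_T,\qquad |\psi_\xi|\le C\e_T\,\eta .
\end{equation}
In particular, for large $T$ the variable $s=\psi/\sqrt X$ satisfies $t/2\le s\le2t$.

\medskip
{\sc Step 2. Barriers.} Put $\Theta_\pm=X^{-\beta_\pm}h_\pm(s)$. We claim that for large $T$
\begin{equation}\label{barrier}
\Lc_\psi\Theta_+\le0\le\Lc_\psi\Theta_-\qquad\text{a.e.\ in }Q .
\end{equation}
For any function of the form $\Theta=H(X,\psi)$ the chain rule gives
\begin{align*}
\Lc_\psi\Theta={}&H_{\psi\psi}|\nabla\psi|^2-H_X(\psi_\eta X_\xi-\psi_\xi X_\eta)\\
&+H_X\Delta X+H_{XX}|\nabla X|^2+2H_{X\psi}\nabla X\cdot\nabla\psi+H_\psi\Delta\psi .
\end{align*}
Take $H=X^{-\beta}h(s)$, omitting the index $\pm$. By \eqref{prof1}$_2$,
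$$|H_{\psi\psi}|+|H_X|+X|H_{XX}|+\psi|H_{X\psi}|+\frac s{\sqrt X}|H_\psi|\le CX^{-\beta-1}\tilde h .$$
By \eqref{propX}, \eqref{estF} and \eqref{estpsi} we have $|\nabla X\cdot\nabla\psi|\le C\e_T\psi$ and $|\Delta\psi|\le C\e_Ts/\sqrt X$. Therefore
\begin{equation}\label{LTheta}
X^{\beta+1}\Lc_\psi\Theta=h''+X_\xi\Bigl(\frac s2h'+\beta h\Bigr)+O(\e_T)\,\tilde h .
\end{equation}

If $s\le S$, then $1-X_\xi\le C/T$ by \eqref{propX}. So we may replace $X_\xi$ by $1$ in \eqref{LTheta}, and \eqref{barrier} follows from \eqref{prof1}$_1$. If $s>S$, then $\Theta_-=0$. For $\Theta_+$, inequalities \eqref{prof2} and $X_\xi\ge\frac1{19}$ show that the right-hand side of \eqref{LTheta} is at most $(-\frac1{38}+C\e_T)h_+$. This proves \eqref{barrier}, and we now fix $T$.

\medskip
{\sc Step 3. A fixed point.} We have $0\le\Theta_-\le\Theta_+$, and $\Theta_+\to0$ at infinity. Solve $\Lc_\psi\omega=0$ with boundary values $\Theta_+$ in bounded domains exhausting $Q$. By \eqref{barrier} and the maximum principle, we obtain in the limit a function $\omega\in C_0(\bar Q)$ with
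\begin{equation}\label{sand}
\Lc_\psi\omega=0\ \text{ in }Q,\qquad \omega=\Theta_+\ \text{ on }\partial Q,\qquad \Theta_-\le\omega\le\Theta_+ .
\end{equation}
It is unique, again by the maximum principle. Since $t/2\le s\le2t$, we have $h_+(s)\le2\cdot4^nh_+(t)$. Hence $\omega\in\K$.

The coefficients of $\Lc_\psi$ are bounded and the boundary data are locally Lipschitz, uniformly in $f\in\K$. So the functions $\omega$ satisfy uniform local H\"older estimates up to the Lipschitz boundary of $Q$. They also tend to zero uniformly at infinity, so they form a precompact subset of $\K$. If $f_j\to f$ in $\K$, then $\psi_j\to\psi$ in $C^1_{\rm loc}$, and uniqueness gives $\omega_j\to\omega$. By Schauder's theorem the map $f\mapsto\omega$ has a fixed point.

We extend the corresponding $\psi$ and $\omega$ as odd functions of $\eta$. This gives a solution of \eqref{sys} in $\{X>T\}$, which is smooth by elliptic regularity.

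\medskip
{\sc Step 4. Return to the plane of $z$.} Since $a>\frac65$, we have $\pi/a<\frac56\pi$. In the sector $|\arg\zeta|\le\frac56\pi$ we have $c|\zeta|\le X\le|\zeta|$. So for large $T_1$,
$$\Sigma:=\{|\zeta|>2T_1,\ |\arg\zeta|<\pi/a\}\ \subset\ \Sigma':=\{|\zeta|>T_1,\ |\arg\zeta|<\tfrac56\pi\}\ \subset\ \{X>T\}.$$
The map $\zeta\mapsto z$ takes $\Sigma$ conformally onto a cut domain $\Omega_*$. It takes $\Sigma'$ onto a wider sector $\Omega_*'$ on the Riemann surface of the logarithm. Define $\we$ by $\we^\bot=\nabla_z\psi$. As $\Omega'_*$ is simply connected, there is a pressure with which $\we$ solves \eqref{NS}. We check the required properties in turn.

By \eqref{estpsi}, $|\we|\le C|\zeta|^{-\kappa/2}$. So $\we$ is bounded and tends to zero at infinity. Further, by \eqref{sand} and \eqref{param},
$$\int_{\Omega'_*}\Bigl(\omega^2+\frac{|\we|^2}{|z|^2}\Bigr)\le C\int_T^\infty X^{\kappa+2\sigma-\frac32}\,dX+C\int_{\Sigma'}|\zeta|^{-\kappa-2}<\infty .$$
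Cover $\Omega_*$ by disks $B$ whose radii are a small fixed multiple of their distance to the origin, so that the doubled disks $2B$ lie in $\Omega_*'$ and have bounded overlap. Summing the local estimates $\int_B|\nabla\we|^2\le C\int_{2B}(\omega^2+|\we|^2/|z|^2)$, we see that $\we$ is a $D$-solution in $\Omega_*$.

Identity \eqref{gradPhi} keeps its form in conformal coordinates: $\nabla_\zeta\Phi=\omega\nabla_\zeta\psi-\nabla_\zeta^\bot\omega$. By \eqref{sand} and the interior gradient estimate for $\Lc_\psi\omega=0$ in unit disks,
$$|\nabla_\zeta\Phi|\le C|\zeta|^{-1+\sigma}\bigl(1+|\eta|/\sqrt{|\zeta|}\bigr)^{-7}\qquad\text{in }\bar\Sigma .$$
Hence the oscillation of $\Phi$ on the arc $\bar\Sigma\cap\{|\zeta|=\rho\}$ is $O(\rho^{-1/2+\sigma})$, and $\nabla_\zeta\Phi=O(|\zeta|^{-4})$ on the two boundary rays. After adding a constant, $\Phi\to0$ at infinity in $\Sigma$ and $\Phi=O(|\zeta|^{-3})$ on the rays. The elements $|\nabla\Phi|\,ds$ and $|\we|\,ds=|\nabla\psi|\,ds$ are conformally invariant, and $\nabla_\zeta\psi$ is bounded. So Lemma~\ref{lemE} gives $\E(\Omega_*)<\infty$.

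Finally, consider the curve $\eta=\sqrt X$. On it $\arg\zeta\to0$ as $X\to\infty$, and $\frac12\le s\le2$. By \eqref{sand} and \eqref{param},
$$\omega\ge\Theta_-\ge c\,|\zeta|^{-1-\sigma}\ge c\,|z|^{-4/5-\e}$$
along this curve. Theorem~\ref{thsharp} is proved. \qed

\end{document}
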